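\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{atheorem}{Theorem}
\newtheorem{acoro}[atheorem]{Corollary}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it Step #1.}\ }

\begin{document}
\title{On compactness and existence of Poincar\'e--Einstein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conformal infinity of a Poincar\'e--Einstein manifold controls the metric, including its Neumann data, on a collar of definite size. This holds in every dimension at least four, with no assumption on the sign of the Yamabe constant or on the curvature or topology of the filling. In dimension four it bounds the Weyl energy by the Euler characteristic and leads to a compactness theorem.

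As an application, on every closed oriented three-manifold that admits positive scalar curvature we fill all conformal classes of nonnegative Yamabe type by Poincar\'e--Einstein orbifolds, and we compute the Yamabe invariant.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction and statement of results}

Let $\overline X$ be a compact connected manifold of dimension $n+1\ge4$ with connected boundary $M$. A metric $g^+$ on the interior $X$ is \emph{conformally compact Einstein} (CCE) if $\Ric_{g^+}=-ng^+$ and $\rho^2g^+$ extends to a $C^2$ metric on $\overline X$ for a defining function $\rho$. When the conformal class induced on $M$ contains a smooth metric $h$, we call $(X,g^+)$ a \emph{filling} of $h$. By \cite{CDLS}, after a $C^1$ change of coordinates fixing $M$ we have near $M$
\begin{equation}\label{normal}
g^+=x^{-2}(dx^2+h_x),\qquad h_x=h-x^2A_h+\dots+x^ng^{(n)}+\cdots,
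\end{equation}
where $A_h$ is the Schouten tensor. For odd $n$ the family $h_x$ is smooth up to $x=0$. For even $n$ it is a smooth function of $x$ and $x^n\log x$.

Graham and Lee \cite{GL} filled all metrics near the round one on $S^n$. To go beyond perturbation one needs to know that compactness of the boundary metrics implies compactness of their fillings. The obstacle is the Neumann datum $g^{(n)}$, which is not locally determined by $h$. Our starting point is the following result.

\begin{theo}[Chang--Ge {\cite{CG}}]\label{CGthm}
Let $g_i^+$ be CCE metrics on an oriented $4$-manifold $X$. Assume that
\begin{enumerate}
\item the boundary metrics are compact in $C^{k,\alpha}$, $k\ge6$, with positive scalar curvature and Yamabe constants bounded below by a positive number;
\item $\int_X|W_{g_i^+}|^2$ is bounded;
\item $H_2(X;\Z)=H^2(X;\Z)=0$.
\end{enumerate}
Then the scalar flat adapted compactifications are compact in $C^{k,\alpha'}$, $\alpha'<\alpha$, modulo diffeomorphisms fixing the boundary.
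\end{theo}

Loren \cite{Lo} and Mazurowski--Wang--Yao--Zhou \cite{MWYZ} recently removed hypothesis (2) on the ball $B^4$. It is reported in \cite{MWYZ} that Chang and Ge have also strengthened their theorem in a revised manuscript. Both \cite{Lo} and \cite{MWYZ} work in dimension four with positive scalar curvature at infinity. In higher dimensions, compactness was obtained in \cite{CGJQ} under a smallness condition; see also the discussion in \cite{CG2}.

Our main theorem says that near infinity no hypothesis is needed. To state it, extend $x$ to all of $X$ by setting $x(q)=\eps\exp d(q,\{x=\eps\})$ outside a thin collar $\{x\le\eps\}$. This does not depend on $\eps$, and $\log x$ is $1$-Lipschitz. We call $\max_Xx$ the \emph{depth} of the filling.

\begin{atheorem}\label{A}
Let $\mathcal H$ be a set of smooth metrics on a closed manifold $M^n$, $n\ge3$.
\begin{enumerate}
\item If $\mathcal H$ is precompact in $C^5$, there are $x_0,C>0$, depending only on $\mathcal H$, such that every filling of every $h\in\mathcal H$ satisfies $|W|_{g^+}\le Cx^2$ on $\{x\le x_0\}$.
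\item If $\mathcal H$ is precompact in $C^\infty$, then $x_0$ can be chosen so that $\{x\le x_0\}$ is a collar on which \eqref{normal} holds with $\frac12h\le h_x\le2h$, and
\[
\|g^{(n)}\|_{C^k(M)}\le C(k,\mathcal H)\quad\text{for every }k.
\]
The families $h_x$ are bounded in $C^\infty([0,x_0]\times M)$ if $n$ is odd. If $n$ is even they are bounded in $C^{n-1}([0,x_0]\times M)$ and in $C^\infty_{\rm loc}((0,x_0]\times M)$.
\end{enumerate}
\end{atheorem}

Thus the Dirichlet data always control the Neumann data. In dimension four we can also treat the interior. We use the following topological condition.
\begin{itemize}
\item[(T)] Some connected oriented covering space of $X$ has zero intersection pairing on $H_2(\,\cdot\,;\Z/p)$ for every prime $p$.
\end{itemize}
It follows from hypothesis (3) of Theorem \ref{CGthm}, and it also holds whenever $\pi_2(X)=0$.

\begin{atheorem}\label{B}
Let $h_i\to h$ in $C^\infty$ on a closed connected $3$-manifold $M$, and let $(X_i,g_i^+)$ be any filling of $h_i$.
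\begin{enumerate}
\item Whatever the sign of the Yamabe constant,
\[
\frac14\int_{X_i}|W|^2+6\Vol\{x\ge x_0\}\le8\pi^2\chi(X_i)+C .
\]
Here it is enough that the $h_i$ be precompact in $C^5$.
\item If $Y(M,[h])\ge0$ and $h$ is not conformal to a flat metric, the depths are bounded.
\item If the depths are bounded, then $\int_{X_i}|W|^2$ is bounded and a subsequence converges to a CCE orbifold with finitely many singular points. If in addition every $X_i$ satisfies {\rm(T)}, the limit is a smooth filling $(X,g^+)$ of $h$. In that case there are diffeomorphisms $\psi_i:\overline X\to\overline X_i$, equal to the identity on $M$, with $\rho^2\psi_i^*g_i^+\to\rho^2g^+$ in $C^\infty(\overline X)$.
\end{enumerate}
\end{atheorem}

We compare this with Theorem \ref{CGthm}. By part (1), hypothesis (2) there is automatic on any fixed $X$, even without positivity. Parts (2) and (3) allow the manifold to vary, weaken the topological hypothesis, and allow the $h_i$ to have zero or negative Yamabe constant.

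The flat case must be excluded. A flat $3$-torus has infinitely many aspherical fillings, and these converge to a hyperbolic cusp \cite{An08}. Some topological hypothesis is also needed to exclude orbifold limits \cite{Bi13}. Four-dimensional statements close to parts (2) and (3), for a fixed $X$, were put forward by Anderson \cite{An08}, together with a degree theory. We do not use the arguments of that paper. A version of Theorem \ref{B} in higher dimensions is Corollary \ref{high}.

The method of proof is the following. The distance from a point $p$ defines a function $u_p$ on $M$, introduced by Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. It is a subsolution of the Yamabe equation, and its critical norm is bounded by the volume ratio at $p$. We derive these facts as in \cite{MWYZ}. Our main observation is that $\max u_p\to\infty$ as $x(p)\to0$, while a subsolution with less than the mass of one sphere is bounded. So the volume ratio tends to one near infinity, uniformly over all fillings. We then turn this into boundary estimates, using eigenfunctions of the Laplacian as coordinates.

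The function $u_p$ also yields rigidity. The phrase ``part of the conformal infinity'' is defined in Section \ref{s1}.

\begin{atheorem}\label{C}
Let $n\ge3$.
\begin{enumerate}
\item A complete connected manifold with $\Ric=-ng^+$ that has Euclidean $\R^n$ as part of its conformal infinity is $\HH^{n+1}$.
\item Let $h$ be locally conformally flat with $Y(M,[h])\ge0$. Then every filling of $h$ for which $\pi_1(M)\to\pi_1(X)$ is injective has constant curvature $-1$.
\end{enumerate}
\end{atheorem}

For $n=3$, part (1) is the Liouville theorem of \cite{Lo,MWYZ}, and we follow the proof in \cite{MWYZ}. In higher dimensions it was obtained under curvature decay assumptions in \cite{CG2,LW}. Part (2) shows, for instance, that a product metric on $S^1\times S^{n-1}$ has only one filling on $S^1\times B^n$. Compare \cite{CYZ}, where nonpositive curvature is assumed.

In the second part of the paper we turn to existence. By Perelman's work, the closed oriented $3$-manifolds that admit positive scalar curvature are the connected sums
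\begin{equation}\label{sum}
M=S^3/\Gamma_1\,\#\cdots\#\,S^3/\Gamma_m\,\#\,l(S^1\times S^2),
\end{equation}
where the finite groups $\Gamma_j\subset SO(4)$ act freely on $S^3$. We allow $\Gamma_j$ to be trivial and take $m\ge1$.

\begin{atheorem}\label{D}
Let $M$ be as in \eqref{sum}. There is an open set of metrics on $M$, containing every metric of nonnegative Yamabe type, each member of which has a CCE orbifold filling. The filling is diffeomorphic to a boundary connected sum of the $B^4/\Gamma_j$ and $l$ copies of $S^1\times B^3$. In particular it is smooth when $M=S^3\#\,l(S^1\times S^2)$.
\end{atheorem}

This open set necessarily contains classes of negative Yamabe type.

\begin{acoro}\label{E}
The Yamabe invariant of the manifold \eqref{sum} is
\[
\sigma(M)=\sigma(S^3)\,\big(\max_j|\Gamma_j|\big)^{-2/3}.
\]
\end{acoro}

For positive classes on a single spherical space form, Theorem \ref{D} and Corollary \ref{E} are due to Loren \cite{Lo}, and for lens spaces independently to \cite{MWYZ}. The idea of measuring distance from a fixed point of the group is theirs. Earlier cases of Corollary \ref{E} are in \cite{BN,AN}. Since the nonpositive values are known from geometrization, the Yamabe invariant of every closed orientable $3$-manifold is now determined.

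One question remains open. We do not know whether the depth stays bounded on a fixed manifold such as $B^4$ when $Y(M,[h])<0$. By Theorem \ref{B} this is the only possible failure of compactness there. Accordingly, we do not prove that every conformal class on $S^3$ has a filling.

The paper has two parts. Part I concerns compactness. Section \ref{s1} contains the volume estimate, and Sections \ref{s2}, \ref{s3} and \ref{s4} prove Theorems \ref{C}, \ref{A} and \ref{B}. Part II concerns existence. We build hyperbolic models in Section \ref{s5}, deform them in Section \ref{s6}, and prove Theorem \ref{D} and Corollary \ref{E} in Section \ref{s7}.

\bigskip
\noindent{\large PART I: Compactness results.}

\section{The volume ratio near infinity}\label{s1}

From now on we write $g$ for the Einstein metric $g^+$, and unmarked operators refer to it. We put
\[
\omega_n=\Vol(S^n),\quad\beta=\tfrac{n-2}2,\quad N=\tfrac{2n}{n-2},\quad J=\tfrac{R_h}{2(n-1)},\quad\Lambda_n=\tfrac{n(n-2)}4\omega_n^{2/n}.
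\]
Thus $\Lambda_n\|f\|_N^2\le\|\nabla f\|_2^2$ is the sharp Sobolev inequality on $\R^n$.

Let $(X,g)$ be complete and connected with $\Ric=-ng$. By the Bishop--Gromov theorem, the ratio of $\Vol B(p,T)$ to the volume of a hyperbolic ball of radius $T$ decreases to a limit $\Theta(p)\le1$. Equality holds only for $\HH^{n+1}$.

We say that a possibly noncompact manifold $(\Omega^n,h)$ is \emph{part of the conformal infinity} if an open subset of $X$ is isometric to $\{0<x<\eps(y)\}\subset\R\times\Omega$ with a metric $x^{-2}(dx^2+h_x)$. Here $\eps$ is positive and continuous, $h_x$ is $C^2$ up to $x=0$, and $h_0=h$. The Einstein equation, recalled in \eqref{FG} below, gives $\p_xh_x=O(x)$ and
\[
\p_xv=-Jx+o(x),\qquad v:=(\det h_x/\det h)^{1/2}.
\]
Fix $p\in X$ and set $r=-\log x$, $t=d(p,\cdot)$ and $b=t-r$. The next two statements were proved for $n=3$ in \cite{MWYZ}, simplifying \cite{DJ,LQS}. We give the argument in general.

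\begin{lemm}\label{lip}
For each compact $K\subset\Omega$ there are $a,C>0$ such that $|d_yb|\le C$ and $0\le\p_xb\le Cx$ almost everywhere on $(0,a)\times K$.
\end{lemm}

\begin{proof}
Take a compact neighborhood $K'$ of $K$. Choose $a$ so small that the box $(0,a]\times K'$ misses $p$, that $\nabla^2r\ge\frac12(g-dr^2)$ and $h_x\ge\frac14h$ on it, and that $K$ is at distance more than $4\pi a$ from $\Omega\setminus K'$.

Along a unit speed geodesic in the box write $\dot r=\cos\theta$ with $0\le\theta\le\pi$. Let $\eta$ be the $dy$-component of its momentum, so that $\sin\theta=x|\eta|_{h_x}$. The Hessian bound gives $\dot\theta\le-\frac12\sin\theta$, hence $\int\sin\theta\le2\pi$. So the projection of the geodesic to $\Omega$ has length at most $4\pi a$. Hamilton's equations give
\[
\tfrac d{ds}|\eta|_{h_x}^2=\dot x\,(\p_xh_x^{-1})(\eta,\eta).
\]

Let $t$ be differentiable at $q\in(0,a)\times K$. The minimizing geodesic from $p$ to $q$ cannot make its last entry into the box through the side. It therefore enters through $\{x=a\}$, with $\theta\le\pi/2$ and $|\eta|\le1/a$. After that $\theta\le\pi/2$, so $x$ decreases and $|\eta|\le C/a$. At $q$ we have $d_yt=\eta$ and $\p_rt=(1-x^2|\eta|^2)^{1/2}$. The lemma follows.
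\end{proof}

Hence $b$ extends to $x=0$. We define positive, locally Lipschitz functions on $\Omega$ by
\[
\phi_p=2e^{-b(0,\cdot)},\qquad u_p=\phi_p^{\,\beta}.
\]

\begin{prop}\label{sub}
The function $u=u_p$ satisfies, in the weak sense on $\Omega$,
\begin{equation}\label{yam}
-\Delta_hu+\beta Ju\le\tfrac{n(n-2)}4u^{N-1},
\end{equation}
and
\begin{equation}\label{mass}
\int_\Omega u^N\,dv_h\le\omega_n\Theta(p).
\end{equation}
If $(X,g)$ is a filling of $h$ and $\Omega=M$, then $\max\phi_p=2/x(p)$.
\end{prop}

\begin{proof}
Write $e^{-\beta t}=x^\beta U$, so that $U=e^{-\beta b}$. The comparison $\Delta t\le n\coth t$ holds in the sense of distributions and gives
\[
\big(\Delta+\beta(n-\beta)\big)e^{-\beta t}\ge-\frac{2n\beta}{e^{2t}-1}\,e^{-\beta t}.
\]
We have $\Delta=x^{n+1}v^{-1}\p_x(x^{1-n}v\,\p_x)+x^2\Delta_{h_x}$ and $1-n+2\beta=-1$. Dividing by $x^{\beta+2}$, we obtain
\[
\frac xv\,\p_x\Big(\frac vx\,\p_xU\Big)+\Delta_{h_x}U+\beta\frac{\p_xv}{xv}U\ge-\frac{2n\beta\,U^{1+2/\beta}}{1-x^2U^{2/\beta}} .
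\]
Let $0\le\psi\in C_c^\infty(\Omega)$. By Lemma \ref{lip}, the function $m(x)=\int x^{-1}v\,\p_xU\,\psi\,dv_h$ is bounded. Integrating the last inequality against $\psi v\,dv_h$ gives $xm'(x)\ge-c+o(1)$ in the sense of distributions as $x\to0$, where
\[
c=\int_\Omega\Big(U\Delta_h\psi-\beta JU\psi+2n\beta U^{1+2/\beta}\psi\Big)\Big|_{x=0}dv_h .
\]
If $c<0$, then $m$ is unbounded. So $c\ge0$, which is \eqref{yam} for $u=2^\beta U(0,\cdot)$.

Next, $b$ converges uniformly over each compact $K\subset\Omega$, and $dv_g=x^{-n-1}v\,dx\,dv_h$. So the part of $B(p,T)$ in $(0,a)\times K$ has volume $(1+o(1))\frac1ne^{nT}\int_Ke^{-nb(0,\cdot)}$. A hyperbolic ball has volume $(1+o(1))\frac1n2^{-n}\omega_ne^{nT}$. This proves \eqref{mass}.

Finally, in a filling $d(p,\{x=\eps\})=\log(x(p)/\eps)$ for small $\eps$. Hence $\min b(\eps,\cdot)=\log x(p)$.
\end{proof}

We now state the main result of this section.

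\begin{theo}\label{vol}
Let $\mathcal H$ be a set of smooth metrics on $M$ that is precompact in $C^0$ and has scalar curvature uniformly bounded below. For each $\eps>0$ there is $x_\eps>0$ such that, in every filling of every $h\in\mathcal H$,
\[
x(p)\le x_\eps\quad\Longrightarrow\quad\Theta(p)>1-\eps .
\]
\end{theo}

\begin{proof}
Suppose $\Theta(p)\le1-\eps$ and let $u=u_p$. We bound $u$ by the argument of Brezis--Kato \cite{BK}. Aubin's inequality \cite{Au} says that for each $\kappa>0$ there is $B$ such that
\[
(1-\kappa)\Lambda_n\|f\|_N^2\le\|\nabla f\|_2^2+B\|f\|_2^2\qquad\text{for }f\in H^1(M,h).
\]
By precompactness, $B$ can be taken uniform on $\mathcal H$. Let $1<q\le N/2$. Test \eqref{yam} with $u^{2q-1}$, and apply H\"older's inequality and \eqref{mass}:
\[
\frac{2q-1}{q^2}\|\nabla u^q\|_2^2\le C\|u^q\|_2^2+(1-\eps)^{2/n}\Lambda_n\|u^q\|_N^2 .
\]
Choose $q$ and $\kappa$ so that $(1-\kappa)(2q-1)q^{-2}>(1-\eps)^{2/n}$. The last term can then be absorbed. Since $\|u^q\|_2$ is bounded by \eqref{mass}, we obtain $\|u\|_{qN}\le C(\eps,\mathcal H)$.

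Thus $-\Delta_hu\le\gamma u$ with $\gamma$ bounded in $L^{qn/2}$, and $qn/2>n/2$. Moser iteration gives $\max u\le C(\eps,\mathcal H)$. As $\max\phi_p=2/x(p)$, this is a lower bound for $x(p)$.
\end{proof}

\begin{coro}\label{hyp}
Let $(X_i,g_i)$ be fillings of metrics in such a set $\mathcal H$, and suppose $x(p_i)\to0$. Then $(X_i,g_i,p_i)$ converges smoothly to $\HH^{n+1}$.
\end{coro}

\begin{proof}
Since $\log x$ is $1$-Lipschitz, $\Theta\to1$ uniformly on $B(p_i,R)$ for each $R$. Einstein manifolds whose balls have almost maximal volume have harmonic radius bounded below \cite{An90}. So every subsequence has a smooth limit. Its balls have hyperbolic volume, so it is $\HH^{n+1}$.
\end{proof}

\section{Rigidity results for hyperbolic metrics}\label{s2}

\begin{proof}[Proof of Theorem \ref{C}]
(1) Let $u=u_p$ on $\R^n$. Let $\zeta$ be a cutoff equal to $1$ on $B_R$, supported in $B_{2R}$, with $|\nabla\zeta|\le2/R$. Testing \eqref{yam} with $\zeta^2u$ gives
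\[
\Lambda_n\|\zeta u\|_N^2\le\int|\nabla(\zeta u)|^2\le\tfrac{n(n-2)}4\int u^N+C\|u\|^2_{L^N(\R^n\setminus B_R)} .
\]
Letting $R\to\infty$ we find $\int u^N\ge\omega_n$. By \eqref{mass}, $\Theta(p)=1$.

(2) Choose $h$ in its conformal class with $R_h\ge0$. Let $\widetilde X$ be the universal cover of $X$, and let $\Omega$ be a component of the preimage of $M$. By hypothesis $\Omega$ is simply connected, so it has a conformal immersion into $S^n$. By \cite[Proposition 2.2]{SY}, its Yamabe constant is that of $S^n$:
\[
\Lambda_n\|f\|_N^2\le\int_\Omega|\nabla f|^2+\beta Jf^2\qquad\text{for compactly supported }f.
\]

Take $p\in\widetilde X$ outside the lifted collar and let $u=u_p$. The constants in Lemma \ref{lip} are then uniform over $\Omega$, so $\log u$ is uniformly Lipschitz. Since $u\in L^N$ and $\Omega$ covers a closed manifold, $f=(u-\eps)_+$ has compact support for every $\eps>0$. Testing \eqref{yam} with $f$ and using $J\ge0$, we get
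\[
\Lambda_n\|f\|_N^2\le\int|\nabla f|^2+\beta Juf\le\tfrac{n(n-2)}4\int u^N .
\]
Letting $\eps\to0$ gives $\int u^N\ge\omega_n$. Hence $\Theta(p)=1$ and $\widetilde X=\HH^{n+1}$.
\end{proof}

In constant curvature $-1$, the shape operator $\mathcal S$ of the level sets of $r$ solves $\p_r\mathcal S+\mathcal S^2=1$. Hence $e^{2r}(\mathcal S-1)(\mathcal S+1)^{-1}$ is parallel along the normal geodesics, and this forces
\begin{equation}\label{const}
h_x=(1-\tfrac12x^2A_h)^2h .
\end{equation}

\begin{coro}\label{unique}
Let $h$ be as in Theorem \ref{C}(2). Any two fillings of $h$ for which $\pi_1(M)\to\pi_1(X)$ is an isomorphism are isometric by a map equal to the identity on $M$.
\end{coro}

\begin{proof}
Both are hyperbolic, and by \eqref{const} their collars are isometric. This isometry lifts to a $\pi_1(M)$-equivariant isometry between connected open subsets of $\HH^{n+1}$. The lift extends to all of $\HH^{n+1}$, remains equivariant, and descends.
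\end{proof}

\section{Proof of Theorem \ref{A}}\label{s3}

In this section $\mathcal H$ is precompact in $C^5$ and $(X,g)$ fills some $h\in\mathcal H$. Constants do not depend on the filling.

\subsection{Eigenfunctions as coordinates}
We use the eigenfunctions of Lee \cite{Lee95}, which Qing \cite{Q} applied to the rigidity problem. For $f\in C^\infty(M)$ there is a unique $V_f$ with
\begin{equation}\label{Vf}
\Delta V_f=(n+1)V_f,\qquad xV_f=f+\frac{x^2}{2n}(\Delta_hf+Jf)+O(x^{7/2}).
\end{equation}
The remainder estimate holds for all covariant derivatives, with constants that may for now depend on the filling. Indeed, the displayed terms solve the equation up to $O(x^3|\log x|)$, and $\Delta-(n+1)$ is invertible on weighted H\"older spaces with weight in $(-1,n+1)$ \cite{GL}.

Let $V>0$ be the solution for $f\equiv1$, and put $\rho=1/V$. Set
\[
T_f=\nabla^2V_f-V_fg,\qquad G_{ff'}=\langle\nabla V_f,\nabla V_{f'}\rangle-V_fV_{f'}.
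\]
Bochner's formula gives
\begin{equation}\label{boch}
\Delta G_{ff'}=2\langle T_f,T_{f'}\rangle .
\end{equation}

\begin{lemm}\label{grad}
We have $|\nabla V_f|^2\le V_f^2+C\|f\|_{C^2}^2$. Moreover $x\le2\rho$ everywhere, and $\rho\le2x$ where $x$ is less than a uniform constant.
\end{lemm}

\begin{proof}
The function $G_{ff}$ is subharmonic, and by \eqref{Vf} its boundary value is $|df|_h^2-\frac2nf(\Delta_hf+Jf)$. This proves the first claim.

In particular $\operatorname{arcsinh}(V/c)$ is $1$-Lipschitz for a uniform $c>0$. Following a shortest path to infinity, we obtain $V\ge1/x-c^2x/4$.

Now fix $p$. We have $\Delta\cosh t\le(n+1)\cosh t$ weakly, and $\cosh t\ge x(p)/2x$. So $(\cosh t)/V$ is a supersolution of $\operatorname{div}(V^2\nabla\,\cdot)$ whose lower limit at $M$ is at least $x(p)/2$. By the minimum principle at $p$, $\rho(p)\ge x(p)/2$.
\end{proof}

Fix a chart $(y^1,\dots,y^n)$ of $M$ whose range contains $\overline B_3\subset\R^n$. Extend $y^a|_{\overline B_3}$ to smooth functions $f^a$ on $M$, and write $V_0=V$ and $V_a=V_{f^a}$. Define
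\[
Y^0=\rho,\qquad Y^a=V_a/V,\qquad\Phi=(\rho,Y^1,\dots,Y^n),\qquad w^{\mu\nu}=V^2\langle\nabla Y^\mu,\nabla Y^\nu\rangle .
\]
Where the matrix $w$ is positive definite, $\Phi$ gives local coordinates, and $w$ is the inverse of the metric $\bar g=\rho^2g$ in these coordinates. With $P=\rho^{-2}(w^{00}-1)$ and $Q^a=-\rho^{-1}w^{0a}$, we compute
\begin{equation}\label{Gs}
G_{00}=P,\qquad G_{0a}=Q^a+Y^aP,\qquad G_{ab}=w^{ab}+Y^aQ^b+Y^bQ^a+Y^aY^bP .
\end{equation}
So \eqref{boch} is a second order elliptic system for $w$.

Replacing $V_a$ by $V_a-cV$ translates the coordinates, and multiplying $V$ by a constant dilates them. Neither operation changes $w$. Normalizing each point to $(\rho,Y)=(1,0)$, we can thus write the system as
\[
\mathcal F[w]:=\mathcal F(w,\rho\p w,\rho^2\p^2w)=0
\]
with a universal smooth function $\mathcal F$. At $w=I$ the metric is hyperbolic, the tensors $T$ vanish and the functions $G$ are constant. Hence by \eqref{Gs} the linearization $\mathcal L$ at $I$ is, up to the signs of its components,
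\begin{equation}\label{L}
\begin{aligned}
(\mathcal Lk)^{00}&=\rho^2\Delta_{\HH}(\rho^{-2}k^{00}),\\
(\mathcal Lk)^{0a}&=\rho\,\Delta_{\HH}(\rho^{-1}k^{0a})-2\rho\,\p_ak^{00},\\
(\mathcal Lk)^{ab}&=\Delta_{\HH}k^{ab}-2\rho(\p_ak^{0b}+\p_bk^{0a})+2\delta^{ab}k^{00}.
\end{aligned}
\end{equation}

By \eqref{normal} and \eqref{Vf}, $\Phi$ is a $C^2$ local diffeomorphism near $\overline B_3\subset M$, and there $w=w_*+O(\rho^{5/2})$ with all $\rho\p$-derivatives. Here
\begin{equation}\label{wstar}
w_*^{00}=1+\rho^2e^{00}(Y),\qquad w_*^{0a}=\rho\,e^{0a}(Y),\qquad w_*^{ab}=h^{ab}(Y)+\rho^2e^{ab}(Y).
\end{equation}
The $e^{\mu\nu}$ are universal expressions in the $2$-jet of $h$ which vanish when $h$ has constant coefficients. Now $\mathcal F[w_*]$ is $O(\rho^{5/2})$ and is smooth in $\rho$. So it equals $\rho^3$ times a smooth function of $\rho$ and the $4$-jet of $h$.

\subsection{An $\eps$-regularity result}
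Let $D_R=(0,R)\times B_R$. We write $\|k\|_{m,\lambda;D}$ for the $C^{m,1/2}(D)$ norm of $\rho^{-\lambda}k$, taken with respect to the hyperbolic metric. We write $k=O_b(\rho^\lambda)$ if every derivative $(\rho\p_\rho)^j\p_Y^\alpha k$ is $O(\rho^\lambda)$.

\begin{lemm}\label{eps}
There is $\eps_1=\eps_1(n)>0$ with the following property. Suppose that $\mathcal F[w]=0$ on $D_2$, that $\|w-w_*\|_{2,5/2;D_2}$ is finite, and that
\[
\|w-I\|_{2,0;D_2}+\|w_*-I\|_{2,0;D_2}\le\eps_1 .
\]
Then
\[
\|w-w_*\|_{2,5/2;D_1}\le C(n)\big(1+\|\mathcal F[w_*]\|_{0,5/2;D_2}\big).
\]
If $w_*$ is smooth up to $\rho=0$ and $\mathcal F[w_*]=O(\rho^3)$, then $w-w_*=O_b(\rho^{5/2})$ on $D_1$, with constants depending only on the $C^m$ norms of $w_*$.
\end{lemm}

\begin{proof}
\step1 For $k$ with bounded support and finite norm we have
\begin{equation}\label{lin}
\|k\|_{2,5/2}\le C\|\mathcal Lk\|_{0,5/2}.
\end{equation}
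To see this, note that $\Delta_{\HH}\rho^s=-s(n-s)\rho^s$, so $\rho^s$ is a barrier for $0<s<n$. Apply the maximum principle and the Schauder estimates to the three lines of \eqref{L} in turn, with $s=\frac12,\frac32,\frac52$. The estimate \eqref{lin} persists for $\mathcal L+E$ whenever $E$ is a second order operator in $\rho\p$ whose coefficients are small in $\|\cdot\|_{0,0}$.

\step2 The difference $k=w-w_*$ solves such an equation, $(\mathcal L+E)k=-\mathcal F[w_*]$. Let $1\le R<R'\le2$, and cut $k$ off between $D_R$ and $D_{R'}$. The commutator gains a factor $\rho$, so
\begin{equation}\label{cut}
\|k\|_{2,5/2;D_R}\le C(R'-R)^{-3}\big(\|(\mathcal L+E)k\|_{0,5/2;D_{R'}}+\|k\|_{2,3/2;D_{R'}}\big).
\end{equation}
Splitting the box at $\rho=\eta$ gives $\|k\|_{2,3/2}\le C\eta\|k\|_{2,5/2}+C\eta^{-3/2}\|k\|_{2,0}$. Choose $\eta$ to be a small multiple of $(R'-R)^3$. Then $\varphi(R)=\|k\|_{2,5/2;D_R}$ is bounded and satisfies
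\[
\varphi(R)\le\tfrac12\varphi(R')+C(R'-R)^{-8}\big(1+\|\mathcal F[w_*]\|_{0,5/2;D_2}\big).
\]
The usual iteration over nested boxes gives the first claim, on any $D_R$ with $R<2$.

\step3 Under the further hypotheses, interior Schauder estimates bound $\|k\|_{m,5/2}$ for all $m$ on smaller boxes. Let $k'$ be a difference quotient of $k$ in a $Y$-direction. Then $\|k'\|_{2,5/2}$ is finite, and $\|k'\|_{2,3/2}\le C\|k\|_{3,5/2}$. Also $k'$ solves an equation $(\mathcal L+E')k'=f'$ with $E'$ small and $\|f'\|_{0,5/2}\le C$. So \eqref{cut} bounds $\|\p_Yk\|_{2,5/2}$.

The same argument applies inductively to $\p_Y^\alpha k$. At each stage the right side consists of $\p_Y^\alpha\mathcal F[w_*]$ and of terms that contain a lower tangential derivative of $k$, already estimated, as a factor.
\end{proof}

\begin{lemm}\label{geo}
Suppose that $g$ is Einstein on $D_1$, that $w$ is uniformly positive, and that $w-w_*=O_b(\rho^{5/2})$ with $w_*$ smooth and of the form \eqref{wstar}. Then there is $x_1>0$ such that geodesic normal coordinates $(x,y)\in(0,x_1]\times B_{1/2}$ exist in $D_1$, with $x/\rho=1+O_b(\rho^2)$ and $y=Y+O_b(\rho^2)$. In these coordinates $h_x=h-x^2A_h+O_b(x^3)$.

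More generally, for each integer $m$, $h_x$ is a finite sum of terms $x^j(\log x)^ie_{ji}(y)$ with $j\le m$, plus $O_b(x^{m+1/2})$. The number $x_1$, the remainders and the $C^k$ norms of the $e_{ji}$ are controlled by the constants in the hypotheses.
\end{lemm}

\begin{proof}
Put $x=\rho e^\omega$. The equation $|d\log x|_g=1$ reads
\[
2w^{0\mu}\p_\mu\omega+\rho\,w^{\mu\nu}\p_\mu\omega\,\p_\nu\omega=\rho^{-1}(1-w^{00}),\qquad\omega|_{\rho=0}=0.
\]
For small $\rho$ and $|\p_Y\omega|\le1$ it takes the form $\p_\rho\omega=H(\rho,Y,\p_Y\omega)$. Here $H=O_b(\rho)$, and so are all its derivatives in the last argument. The characteristics are ordinary differential equations in $\rho$, and the starting point $y$ is a smooth parameter. They give the asserted coordinates, and $h_x=h+O_b(x^2)$.

With $\mathsf D=x\p_x$, the tangential Einstein equation is (see \cite{Gr})
\begin{equation}\label{FG}
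\mathsf D(\mathsf D-n)h_x-(\tr\mathsf Dh_x)h_x=(\mathsf Dh_x)h_x^{-1}(\mathsf Dh_x)-\tfrac12(\tr\mathsf Dh_x)\mathsf Dh_x+2x^2\Ric(h_x),
\end{equation}
where traces are taken with $h_x$. Put $e=h_x-h$. Then $\mathsf D(\mathsf D-n)e-(\tr_h\mathsf De)h$ equals $2x^2\Ric(h_x)$ plus terms at least quadratic in $(e,\mathsf De)$. The operator on the left is $\mathsf D(\mathsf D-n)$ on trace-free tensors and $\mathsf D(\mathsf D-2n)$ on multiples of $h$.

Suppose $e$ has an expansion with remainder $O_b(x^\lambda)$, where $\lambda$ is a half-integer. Since $e=O_b(x^2)$, the right side has one with remainder $O_b(x^{\lambda+2})$. Integrating the equation in $x$ gives the same for $e$. The homogeneous solutions $x^n$ and $x^{2n}$ enter with coefficients bounded in terms of the right side and the Cauchy data at $x=x_1$. We start from $\lambda=\frac32$ and iterate. The first step gives $e=-x^2A_h+O_b(x^3)$.
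\end{proof}

\subsection{The coordinates have a definite size}
Let $\eps=\eps(n)>0$ be small; it is fixed in Step 1 below. Given a metric in the $C^5$ closure of $\mathcal H$ and a point of $M$, we can magnify the metric by a constant and choose a chart centered at the point so that
\begin{equation}\label{small}
\|w_*-I\|_{C^3([0,1]\times B_3)}\le\eps/2
\end{equation}
for all nearby metrics. Magnification only multiplies $x$ and $\rho$ by a constant. By compactness, finitely many such charts suffice for all of $\mathcal H$, and we may take their balls $B_{1/4}$ to cover $M$.

\begin{prop}\label{box}
For a chart satisfying \eqref{small} there are uniform $\tau,C>0$ such that $\Phi$ maps an open subset of $\overline X$ diffeomorphically onto $[0,\tau)\times B_1$, extending the chart. On this set $|w-I|\le\eps$ and $\|w-w_*\|_{2,5/2}\le C$. If $\mathcal H$ is precompact in $C^\infty$, then $w-w_*=O_b(\rho^{5/2})$ uniformly.
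\end{prop}

\begin{proof}
\step1 We first show that $C^0$ control is enough. Suppose that $\Phi$ gives coordinates on a box in which $|w-I|\le\eps$, and that $\rho$ is smaller there than a suitable uniform constant. By Lemma \ref{grad} and Corollary \ref{hyp}, the unit ball about each point $q$ of the box is smoothly close to a hyperbolic ball.

Let $q$ lie in a slightly smaller box. On a ball of definite radius about $q$, the eigenfunctions $V/V(q)$ and $V_a-Y^a(q)V$ are bounded by a dimensional constant. Hence so are their derivatives of each order. It follows that $\|w\|_{3,0}\le C(n)$ on the smaller box. By interpolation, $\|w-I\|_{2,0}\le C(n)\eps^\theta$ for some $\theta(n)>0$. We fix $\eps$ so small that Lemma \ref{eps} applies. It now suffices to find a box of definite size on which $|w-I|\le\eps$.

\step2 For $z\in\overline B_2$, consider lifts through $\Phi$ of the segments $[0,\ell)\times\{z\}$ that start at $z\in M$ and along which $|w-I|<\eps$. Let $\ell(z)$ be the supremum of the $\ell\le1$ for which such a lift exists.

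Since $\Phi$ is a local diffeomorphism where $|w-I|<2\eps$, the lifts are unique and the function $\ell$ is positive and lower semicontinuous. Together the lifts form an open embedding of $\{\rho<\ell(z)\}$ into $\overline X$ that inverts $\Phi$. If $\ell(z)<1$, then by completeness the lift has an endpoint, and $|w-I|=\eps$ there.

We claim that $\ell(z)\ge c(2-|z|)$ with $c$ uniform. Suppose not. Then there is a sequence of fillings for which the minimum of $\ell(z)/(2-|z|)$ over $B_2$ tends to zero. Let it be attained at $z_i$. Put $\tau_i=\ell(z_i)$ and $d_i=2-|z_i|$, and let $p_i$ be the endpoint of the lift over $z_i$. Then $d_i/\tau_i\to\infty$, and $\ell\ge\tau_i/2$ on the ball of radius $d_i/2$ about $z_i$.

\step3 Replace $V$ by $\tau_iV$ and $V_a$ by $V_a-z_i^aV$. Then $\Phi(p_i)=(1,0)$, and $|w-I|\le\eps$ on boxes $(0,\frac12)\times B_{R_i}$ with $R_i\to\infty$. We pass to a subsequence. The rescaled $w_*$ converge to a constant matrix $w_\infty=\operatorname{diag}(1,h_\infty^{-1})$, and $|w_\infty-I|\le\eps/2$.

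Since $x(p_i)\le2\tau_i\to0$, Corollary \ref{hyp} shows that $(X_i,g_i,p_i)\to(\HH^{n+1},p)$. By Lemma \ref{grad} the functions $V,V_a$ converge smoothly to eigenfunctions on $\HH^{n+1}$, which we denote by the same letters. They satisfy
\[
V>0,\qquad V+|V_a|\le Ce^{d(p,\cdot)},\qquad|w(p)-I|=\eps .
\]

By Step 1 and Lemma \ref{eps}, the rescaled norms $\|w-w_*\|_{2,5/2}$ are bounded on $(0,\frac18)\times B_{R_i/2}$. So in the limit $(\rho,Y)$ are coordinates on an open subset of $\HH^{n+1}$, with range $(0,\frac18)\times\R^n$, and $\|w-w_\infty\|_{2,5/2}\le C$ there. Apply the second part of Lemma \ref{eps} to the limit, with $w_\infty$ in place of $w_*$, and then apply Lemma \ref{geo}. We get normal coordinates on $(0,x_1]\times\R^n$ in which $h_x=h_\infty+O_b(x^3)$. By \eqref{const}, $h_x\equiv h_\infty$. Hence $(x,y)$ extend to standard half-space coordinates on all of $\HH^{n+1}$.

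\step4 Let $\Upsilon$ be any of the functions $xV-1$ and $xV_a-y^a$. Then $\Upsilon$ tends to zero locally uniformly as $x\to0$, and
\[
\p_x^2\Upsilon-\frac{n+1}x\p_x\Upsilon+\Delta_y\Upsilon=0,\qquad|\Upsilon|\le C(1+x^2+|y|^2).
\]
Here $\Delta_y$ and $|y|$ refer to $h_\infty$. Applied to $(2x^2+|y|^2)^{3/2}$, the same operator gives at most $(6-3n)(2x^2+|y|^2)^{1/2}\le0$. Using small multiples of this barrier on large half-balls, we find $\Upsilon\equiv0$.

Hence $(\rho,Y)=(x,y)$ and $w\equiv w_\infty$ on $\HH^{n+1}$. This contradicts $|w(p)-I|=\eps$. The claim of Step 2 follows, and with it the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The boxes of Proposition \ref{box} contain a $\bar g$-ball of uniform radius about every point of $M$. Suppose $x(q)\le x_0$. A shortest path from $q$ to infinity has $\bar g$-length $\int\rho\,ds\le2\int x\,ds\le2x_0$. So for small $x_0$ the point $q$ lies in one of the boxes. There $\bar g$ is bounded in $C^2$, and therefore $|W|_g=\rho^2|W|_{\bar g}\le Cx^2$. This proves (1).

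For (2), Lemma \ref{geo} shows that the normal geodesics from $M$ define a local diffeomorphism $(0,x_0]\times M\to X$. If two of them meet, both lie in a single box once $x_0$ is small, and there they cannot meet. So the map is an embedding, and its image is $\{x\le x_0\}$.

The bounds on $h_x$ and $g^{(n)}$ are contained in Lemma \ref{geo}. Indeed, the expansion found there must be the expansion \eqref{normal}. That one has no logarithms when $n$ is odd, and none before order $n$ when $n$ is even.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s4}

We first bound the depth. This works in every dimension.

\begin{prop}\label{depth}
Let $h_i\to h$ in $C^\infty(M^n)$, where $Y(M,[h])\ge0$ and $h$ is not conformal to a Ricci flat metric. Then the depths of all fillings of the $h_i$ are uniformly bounded.
\end{prop}

\begin{proof}
Multiplying all $h_i$ by a fixed positive function changes the depths by a bounded factor. So we may assume $R_h\ge0$. Suppose that $x(p_i)\to\infty$ in some sequence of fillings. By Theorem \ref{A}, a subsequence of the collars converges to an Einstein metric \eqref{normal} on $(0,x_0]\times M$.

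In the limit, the mean curvature $H=\Delta r$ of the level sets satisfies
\begin{equation}\label{ricc}
\p_r(H-n)=-2(H-n)-\tfrac1n(H-n)^2-|\mathring{\mathcal S}|^2 .
\end{equation}
So $e^{2r}(H-n)$ is nonincreasing in $r$. It tends to $J\ge0$, and hence $H\ge n$.

The functions $v_i=d(p_i,\cdot)-r+r(p_i)$ are nonnegative and $2$-Lipschitz. Each vanishes at a point of $\{x=x_0/2\}$ nearest to $p_i$. They satisfy $\Delta v_i\le n\coth d(p_i,\cdot)-\Delta r$. A subsequence converges on the collar to a function $v\ge0$ that has an interior zero and satisfies $\Delta v\le n-H\le0$ weakly.

By the strong minimum principle $v\equiv0$, so $H\equiv n$. Then \eqref{ricc} gives $\mathring{\mathcal S}=0$, so $h_x\equiv h$ and $A_h=0$. Thus $h$ is Ricci flat, a contradiction.
\end{proof}

Next we exclude interior bubbles. The argument is a variant of the one in \cite[Section 6]{CG}.

\begin{lemm}\label{ALE}
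Let $E$ be the compact core of a non-flat, oriented, Ricci flat ALE $4$-manifold. Then the intersection pairing on $H_2(E;\Z/p)$ is nonzero for some prime $p$.
\end{lemm}

\begin{proof}
A Ricci flat $4$-manifold with two ends splits, and is then flat. Applying this to $E$ and its covers, we see that $\p E=S^3/\Gamma$ is connected and that $\pi_1(\p E)\to\pi_1(E)$ is onto. Hence $b_1(E)=0$, and $H_3(E)\cong H^1(E,\p E)=0$ over every field. By Bishop's theorem, $\Gamma$ is nontrivial.

Suppose that all the pairings vanish. Then the rational intersection form vanishes too. It is nondegenerate, because $\p E$ is a rational homology sphere. So $b_2(E)=0$, $\chi(E)=1$, and the signature is zero.

Over $\Z/p$, the equality $\chi(E)=1$ gives $\dim H_2(E)=\dim H_1(E)=:a_p$. The map $H_2(E)\to H_2(E,\p E)$ is zero, so the sequence
\[
0\to H_2(E,\p E)\to H_1(\p E)\to H_1(E)\to0
\]
is exact. By duality, $\dim H_1(\p E;\Z/p)=2a_p$. Thus the abelianization of $\Gamma$ has even $p$-rank for every $p$.

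In the list of groups acting freely and orthogonally on $S^3$ \cite{Mi}, this leaves only the binary icosahedral group and the binary dihedral groups of order divisible by $8$. They act as subgroups of $SU(2)$, of type $E_8$ or $D_k$ with $k\ge4$. Let $k\ge4$ be the rank of the diagram.

For any Ricci flat ALE manifold with this end, the Gauss--Bonnet and signature formulas give \cite{Na}
\[
3|\operatorname{sign}-\eta|\le2\big(\chi-1/|\Gamma|\big),
\]
where $|\eta|$ depends only on $\Gamma$. For $E$ this reads $3|\eta|\le2-2/|\Gamma|$. Kronheimer's manifold \cite{Kr} with the same end has $\chi=k+1$ and $|\operatorname{sign}|=k$, which gives $3|\eta|\ge k-2+2/|\Gamma|$. Hence $k<4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) Let $\rho_0=x_0/2$. The set $\{\rho\le\rho_0\}$ lies in $\{x\le x_0\}$, so it is covered by the boxes of Proposition \ref{box}. It is therefore a collar, and the integral of $|W|^2$ over it is bounded. Along $\{\rho=\rho_0\}$ the area, the second fundamental form and the ambient curvature are bounded. The Gauss--Bonnet formula on $\{\rho\ge\rho_0\}$ then reads
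\[
8\pi^2\chi(X_i)=\int_{\{\rho\ge\rho_0\}}\big(\tfrac14|W|^2+6\big)+O(1).
\]
Since $\{x\ge x_0\}\subset\{\rho\ge\rho_0\}$, this proves (1).

(2) This is Proposition \ref{depth}, since Ricci flat $3$-manifolds are flat.

(3) The cores $\{x\ge x_0\}$ have bounded diameter. By Theorem \ref{vol} and the Bishop--Gromov theorem, all unit balls have volume bounded below. Cheeger and Naber \cite{CN} proved that in a $4$-manifold with $|\Ric|\le3$, the integral of $|Rm|^2$ over a unit ball is bounded in terms of a lower bound for its volume. Hence $\int_{X_i}|W|^2\le C$. The cores subconverge in the orbifold sense by \cite{An89,BKN}, and the collars subconverge smoothly by Theorem \ref{A}.

Now assume (T), and suppose that $\max|W|\to\infty$. Lift a maximum point to the covering space given by (T), and rescale so that the maximum is one. Volumes of balls do not decrease under lifting. So we obtain a complete, oriented, non-flat, Ricci flat limit with Euclidean volume growth. Its curvature is in $L^2$ by \cite{CN}, so it is ALE by \cite{BKN}. For large $i$ its core embeds in the covering space, which contradicts Lemma \ref{ALE}.

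Thus the curvature is bounded, and the cores subconverge smoothly in the Cheeger--Gromov sense. On $\{x_0/2\le x\le x_0\}$ the comparison maps and the normal coordinates differ by maps converging to an isometry. After composing with this isometry we can interpolate between the two. This gives diffeomorphisms $\psi_i$ that are the identity in normal coordinates on $\{x\le x_0/2\}$, and (3) follows.
\end{proof}

\begin{coro}\label{high}
Let $n\ge4$, and let $(X_i,g_i)$ be fillings of metrics $h_i$ as in Proposition \ref{depth}. A subsequence converges, smoothly away from a compact subset of the limit of Hausdorff codimension at least four. If $n$ is even, the $X_i$ are orientable and $\int|W|^{(n+1)/2}$ is bounded, then the convergence is smooth everywhere.
\end{coro}

\begin{proof}
As above, the cores are noncollapsed and of bounded diameter. The first claim follows from Theorem \ref{A} and the codimension four theorem \cite{CN}. Under the further hypotheses, a blow-up limit at a maximum of $|W|$ is ALE \cite{BKN}, with an orientable link $S^n/\Gamma$. For even $n$ this forces $\Gamma$ to be trivial, so the limit is flat. Hence the curvature is bounded.
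\end{proof}

\bigskip
\noindent{\large PART II: Existence results.}

\section{Hyperbolic models}\label{s5}

From now on $n=3$ and $M$ is given by \eqref{sum}. We recall the classical conformally flat structure on $M$.

Let $G_j$ run over the nontrivial groups $\Gamma_j$ and over $l$ infinite cyclic groups, each generated by a conjugate of a dilation. Let each $G_j$ act on $S^3=\R^3\cup\{\infty\}$ so that a neighborhood of $\infty$ is disjoint from its nontrivial translates. Conjugate $G_j$ by $y\mapsto\lambda y+c_j$, where the points $c_j$ are distinct and $\lambda$ is small. Every nontrivial element of $G_j$ then maps the exterior of the ball $B(c_j,C\lambda)$ into that ball. At a definite distance from $c_j$ we have $\sum_{\gamma\in G_j\setminus\{1\}}|\gamma'|^{1/2}\le C\lambda$.

By Klein's combination theorem \cite{Mas}, the $G_j$ generate their free product $G$. It acts freely and properly on an open set $\Omega\subset S^3$, which is an increasing union of spheres with finitely many balls removed. So $\Omega$ is simply connected. With the orientations of the factors suitably chosen, $\Omega/G=M$. The orbifold $(\HH^4\cup\Omega)/G$ is the boundary connected sum in Theorem \ref{D}.

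Summing over reduced words, we see that for small $\lambda$ the series $v=\sum_{\gamma\in G}|\gamma'|^{1/2}$ converges locally uniformly on $\Omega$. Here derivatives are measured in the round metric. The metric $v^4g_{S^3}$ is $G$-invariant. Its scalar curvature is positive, because
\[
(-8\Delta_{S^3}+6)v=6\sum_{\gamma\in G}|\gamma'|^{5/2}.
\]
Let $h_*$ be the resulting metric on $M$.

Let $F=\prod_j\Gamma_j$, and let $G_0$ be the kernel of the natural map $G\to F$. It is a free group. Put
\[
\overline X_0=(\HH^4\cup\Omega)/G_0,\qquad M_0=\Omega/G_0 .
\]
We shall use the following properties.
\begin{itemize}
\item $\overline X_0$ is a compact aspherical manifold, so it satisfies (T).
\item The map $\pi_1(M_0)\to\pi_1(X_0)$ is an isomorphism.
\item $F$ acts on $\overline X_0$, freely on $M_0$, and $M_0/F=M$.
\item Each $\Gamma_j\subset F$ fixes a point of $X_0$.
\end{itemize}
We identify metrics on $M$ with their lifts to $M_0$.

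\section{Continuation of the hyperbolic filling}\label{s6}

Let $\mathcal U$ be the set of metrics on $M$ that have a $C^\infty$ neighborhood over which all fillings of $M_0$ have uniformly bounded depth. It is open. Since $\pi_1(M_0)$ is free, $M_0$ carries no flat metric. So by Theorem \ref{B}(2), $\mathcal U$ contains every metric of nonnegative Yamabe type.

\begin{theo}\label{cont}
Let $h$ lie in the connected component of $\mathcal U$ containing $h_*$. Then $(M_0,h)$ has a filling to which the action of $F$ extends isometrically, and which is equivariantly diffeomorphic to $\overline X_0$.
\end{theo}

We count solutions modulo two, as in \cite{An08,Lo}. We avoid transversality by using real analyticity, an idea from global bifurcation theory \cite{BT}.

\begin{lemm}\label{par}
Let $f:(\R\times\R^d,0)\to(\R^d,0)$ be real analytic. Call a zero $(s,\zeta)$ regular if $\det\p_\zeta f\ne0$ there. Then, in a sufficiently small neighborhood of the origin:
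\begin{enumerate}
\item the closure of the set of regular zeros meets $\{s=0\}$ at most in the origin;
\item for small $s\ne0$ the number of regular zeros over $s$ is finite, and its parity does not depend on $s$.
\end{enumerate}
\end{lemm}

\begin{proof}
Complexify $f$. Let $\mathcal C$ be the union of those irreducible components of the germ $\{f=0\}$ on which the determinant does not vanish identically. By the implicit function theorem, each of them is a curve on which $s$ is nonconstant. So on a small representative of $\mathcal C$, both $s$ and the determinant vanish at most at the origin.

Hence $s:\mathcal C\to\mathbb C$ is a finite map of some degree $m\ge0$. Its fiber over a small $s\ne0$ consists exactly of the $m$ regular complex zeros. For real $s$, the non-real zeros occur in conjugate pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
Join $h_0=h_*$ to $h_1=h$ by a path $h_s$ in $\mathcal U$. Using Bernstein approximation, we may take it polynomial in $s$.

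Let $Z$ be the set of pairs $(s,[X,g])$ of the following kind. Here $s\in[0,1]$, and $(X,g)$ is a filling of $(M_0,h_s)$ to which $F$ extends isometrically. We require $\overline X$ to be equivariantly $C^1$-diffeomorphic to $\overline X_0$, relative to $M_0$. The brackets mean that we identify fillings by isometries that are $C^1$ up to $M_0$ and fix it. Such an isometry is the identity in normal coordinates, so it is unique and equivariant. We write $Z_s$ for the fiber over $s$, and we must show that $Z_1$ is nonempty.

\step1 \emph{$Z$ is a compact metric space.} Write $x_g$ for the function $x$ of a filling $g$. Define the distance between $(s,[g])$ and $(s',[g'])$ to be
\[
|s-s'|+\inf_\psi\Big(\log\operatorname{bilip}(\psi)+\sup\big|\log(x_{g'}\circ\psi/x_g)\big|\Big).
\]
The infimum is over $C^1$ diffeomorphisms fixing $M_0$, and the bi-Lipschitz constant refers to $g$ and $g'$. Suppose the distance is zero. The Arzel\`a--Ascoli theorem, applied to the metrics $x_g^2g$ and $x_{g'}^2g'$, gives an isometry that fixes $M_0$ and preserves $x$. It is the identity in normal coordinates, so the two points coincide.

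By Theorem \ref{B}(3), any sequence in $Z$ has a subsequence that converges smoothly on a fixed manifold, in normal form on a fixed collar. The isometric actions of $F$ also subconverge smoothly, and they all agree on the collar. By \cite{GK}, they are conjugate to the limit action by diffeomorphisms that tend to the identity and equal it on a collar. So the limit lies in $Z$, and the convergence may be taken equivariant. Hence $Z$ is compact, and convergence in $Z$ is the same as smooth equivariant convergence modulo diffeomorphisms.

\step2 \emph{The gauged equation.} Fix $z_0=(s_0,[X,g_0])\in Z$, and let $x$ now denote the normal coordinate of $g_0$. Let $C^m_\lambda$ be the space of $F$-invariant tensors $k$ such that $x^{-\lambda}k$ has finite $C^{m,1/2}$ norm with respect to $g_0$. With $P_s=h_s-x^2A_{h_s}$ and a cutoff $\chi$ on the collar, put
\[
\hat g_s=g_0+\chi(x)\,x^{-2}(P_s-P_{s_0}).
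\]
By \eqref{FG} and the contracted Bianchi identity, or by the formal theory in \cite{Gr}, $\Ric(\hat g_s)+3\hat g_s=O(x^3)$.

Let $B_{\hat g}(g)=-\operatorname{div}_{\hat g}g+\frac12d\tr_{\hat g}g$. Following \cite{GL,Bi00}, define
\[
\mathcal Q(s,k)=\Ric(g)+3g+\delta_g^*B_{\hat g_s}(g),\qquad g=\hat g_s+k .
\]
This is a real analytic map from a neighborhood of $(s_0,0)$ in $\R\times C^2_{5/2}$ to $C^0_{5/2}$. We recall two facts from \cite[Theorem C, Propositions D and E]{Lee06}.
\begin{enumerate}
\item[(i)] The operator $\p_k\mathcal Q(s_0,0)=\frac12(\Delta_L+6):C^2_{5/2}\to C^0_{5/2}$ is Fredholm. Its kernel and cokernel are both identified with its invariant $L^2$ kernel.
\item[(ii)] The operator $2B_{g_0}\delta^*_{g_0}=\nabla^*\nabla+3:C^3_\lambda\to C^1_\lambda$ is invertible for $0\le\lambda\le\frac52$.
\end{enumerate}

Let $\mathcal Z$ be the set of zeros of $\mathcal Q$ near $(s_0,0)$ with $s\in[0,1]$. By elliptic regularity, at such a zero $k$ is small in every $C^m_{5/2}$. The Bianchi identity gives $(\nabla^*\nabla-\Ric_g)B_{\hat g_s}(g)=0$, and $\Ric_g<0$. So $B_{\hat g_s}(g)=0$ by the maximum principle, and $g$ is Einstein. Since $x^2g$ is $C^2$ on $\overline X$, we obtain a map $\pi:\mathcal Z\to Z$.

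Near $M_0$ we have $|d\log x|_g=1+O(x^2)$. Therefore
\begin{equation}\label{xg}
x_g=x\,(1+O(x^2))
\end{equation}
uniformly on $\mathcal Z$, and it follows that $\pi$ is continuous.

\step3 \emph{Near $(s_0,0)$, $\pi$ is a homeomorphism onto a neighborhood of $z_0$.} By (ii) and the implicit function theorem, if $g-\hat g_s$ is small in $C^4_{5/2}$ there is a small vector field $\xi\in C^3_{5/2}$ with
\begin{equation}\label{slice}
B_{\hat g_s}\big((\exp\xi)^*g\big)=0 .
\end{equation}
Moreover, \eqref{slice} has only one solution that is small in $C^3_0$.

Suppose $z_i\to z_0$ in $Z$. By Step 1 there are representatives $g_i$ on $X$, in normal form on a collar, with $g_i-\hat g_{s_i}\to0$ in $C^4_{5/2}$. By \eqref{slice}, $z_i=\pi(s_i,k_i)$ with $k_i\to0$. So $\pi$ maps neighborhoods of $(s_0,0)$ onto neighborhoods of $z_0$.

For injectivity, suppose $(s_i,k_i)$ and $(s_i,k_i')$ tend to $(s_0,0)$ in $\mathcal Z$, and that the corresponding metrics satisfy $g_i=\psi_i^*g_i'$ with $\psi_i$ fixing $M_0$. By \eqref{xg}, $x\circ\psi_i=x(1+O(x^2))$. So $\psi_i$ preserves $dx^2+h_{s_i}$ up to a factor $1+O(x^2)$. The image of a vertical segment of height $x$ then has both length and height equal to $x(1+O(x^2))$. Its endpoint is thus displaced by $O(x^2)$, which means that $d_{g_0}(\psi_i(q),q)\le Cx(q)$ on the collar.

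Every subsequential limit of $\psi_i$ is therefore an isometry of $g_0$ that fixes $M_0$ and preserves $x$, so it is the identity. Hence $\sup_Xd_{g_0}(\psi_i(q),q)\to0$. The $\psi_i$ are isometries between metrics of uniformly bounded geometry, so their derivatives are bounded. By interpolation, $\psi_i=\exp\xi_i$ with $\xi_i\to0$ in $C^3_0$. Both $\xi_i$ and $0$ solve \eqref{slice} for $g_i'$. So $\xi_i=0$ and $k_i=k_i'$ for large $i$.

By (i) and the Lyapunov--Schmidt reduction, $\mathcal Z$ is locally the zero set of a real analytic map $f:\R\times\R^d\to\R^d$. In particular it is locally compact, and the claim follows.

\step4 \emph{Regular points.} Call $(s,[g])\in Z$ \emph{nondegenerate} if every solution $\kappa\in C^2_{5/2}$ of the linearized Einstein equation at $g$ has the form $\delta_g^*\xi$ with $\xi\in C^3_{5/2}$. This notion does not refer to a chart.

At a point of $\mathcal Z$, the Bianchi identity shows as in Step 2 that the kernel of $\p_k\mathcal Q$ consists of the solutions $\kappa$ with $B_{\hat g_s}\kappa=0$. The operator $B_{\hat g_s}\delta_g^*$ is a small perturbation of the one in (ii), so it is invertible. Hence each class of solutions modulo the image of $\delta_g^*$ contains exactly one element of that kernel. So the nondegenerate points correspond to the regular zeros of $f$.

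\step5 \emph{Parity.} Let $\nu(s)$ be the number of nondegenerate points in $Z_s$, and fix $s_0\in(0,1)$. By Lemma \ref{par}(1), the closure of the set of nondegenerate points meets $Z_{s_0}$ in a discrete set. By compactness this set is finite. For $s$ near $s_0$, all nondegenerate points of $Z_s$ lie in small disjoint charts about these finitely many points. By Lemma \ref{par}(2), $\nu(s)$ is finite and of constant parity on a punctured neighborhood of $s_0$. So $\nu$ has the same parity at all points of $(0,1)$ outside a discrete set.

By Corollary \ref{unique}, $Z_0$ consists of the hyperbolic metric alone. It is nondegenerate, since $\Delta_L+6$ has no $L^2$ kernel in nonpositive curvature \cite[Theorem A]{Lee06}. By compactness and Step 3, $\nu(s)=1$ for small $s$. Hence $\nu(s)$ is odd for values of $s$ arbitrarily close to $1$. Since $Z$ is compact, $Z_1$ is nonempty.
\end{proof}

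\section{Existence results and the Yamabe invariant}\label{s7}

\begin{proof}[Proof of Theorem \ref{D}]
Let $Y(M,[h])\ge0$. Move $h$ within its conformal class to a metric $h'$ of constant scalar curvature. If that constant is zero, then $\Ric_{h'}\ne0$. In this case the lowest eigenvalue of the conformal Laplacian has positive derivative along $h'-s\Ric_{h'}$ at $s=0$. So in either case $h$ is joined, through metrics of nonnegative Yamabe type, to a metric of positive scalar curvature.

Marques \cite{Ma} proved that the space of positive scalar curvature metrics on $M$ is path connected modulo diffeomorphisms. So for some diffeomorphism $\psi$, the metric $\psi^*h$ is joined to $h_*$ through metrics of nonnegative Yamabe type. It therefore lies in the component of $\mathcal U$ containing $h_*$, and this component is open.

For any metric in that component, the quotient by $F$ of the filling in Theorem \ref{cont} is the required orbifold. Changing the identification of the boundary by $\psi$, we fill all metrics near $h$.
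\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
Let $h$ have positive Yamabe type. After pulling $h$ back by a diffeomorphism, let $(X,g)$ be the filling of $(M_0,h)$ given by Theorem \ref{cont}. Let $p\in X$ be a point fixed by $\Gamma_j$. Its orbit $Fp$ has at most $|F|/|\Gamma_j|$ points.

The distance to $Fp$ satisfies the same Laplacian comparison as the distance to a point. So the proof of Proposition \ref{sub} shows that $u=\max_{q\in Fp}u_q$ satisfies \eqref{yam}. This function is $F$-invariant, so it descends to $M$. By \eqref{mass},
\[
\int_Mu^6\le\frac1{|F|}\sum_{q\in Fp}\int_{M_0}u_q^6\le\frac{\omega_3}{|\Gamma_j|}.
\]
Testing \eqref{yam} with $u$ gives $\int_M8|\nabla u|^2+R_hu^2\le6\int_Mu^6$. Hence
\[
Y(M,[h])\le6\Big(\int_Mu^6\Big)^{2/3}\le6\,\omega_3^{2/3}|\Gamma_j|^{-2/3}=\sigma(S^3)\,|\Gamma_j|^{-2/3}.
\]

For the reverse inequality, the round metric gives $\sigma(S^3/\Gamma_j)\ge\sigma(S^3)|\Gamma_j|^{-2/3}$. Kobayashi \cite{Ko} proved that $\sigma(S^1\times S^2)=\sigma(S^3)$, and that $\sigma(M_1\#M_2)\ge\min\{\sigma(M_1),\sigma(M_2)\}$ when both are positive. This gives the matching lower bound for $\sigma(M)$.
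\end{proof}

\begin{thebibliography}{MWYZ}
\bibitem[AN]{AN} K. Akutagawa and A. Neves, \emph{3-manifolds with Yamabe invariant greater than that of $\mathbb{RP}^3$}, J. Differential Geom. 75 (2007).
\bibitem[An1]{An89} M. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. 2 (1989).
\bibitem[An2]{An90} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem[An3]{An08} M. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008).
\bibitem[Au]{Au} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976).
\bibitem[BKN]{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
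\bibitem[Bi1]{Bi00} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).
\bibitem[Bi2]{Bi13} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein I}, Invent. Math. 192 (2013).
\bibitem[BN]{BN} H. Bray and A. Neves, \emph{Classification of prime 3-manifolds with $\sigma$-invariant greater than $\mathbb{RP}^3$}, Ann. of Math. 159 (2004).
\bibitem[BK]{BK} H. Brezis and T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}, J. Math. Pures Appl. 58 (1979).
\bibitem[BT]{BT} B. Buffoni and J. Toland, \emph{Analytic Theory of Global Bifurcation}, Princeton University Press, 2003.
\bibitem[CG1]{CG} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e--Einstein metric in dimension 4}, arXiv:2509.18430.
\bibitem[CG2]{CG2} S.-Y. A. Chang and Y. Ge, \emph{A rigidity theorem on conformally compact Einstein manifolds in high dimensions}, arXiv:2601.21441.
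\bibitem[CGJQ]{CGJQ} S.-Y. A. Chang, Y. Ge, X. Jin and J. Qing, \emph{Perturbation compactness and uniqueness for a class of conformally compact Einstein manifolds}, arXiv:2107.03075.
\bibitem[CYZ]{CYZ} S.-Y. A. Chang, P. Yang and R. Zhang, \emph{On the Poincar\'e--Einstein manifolds with cylindrical conformal infinity}, arXiv:2509.20325.
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem[CDLS]{CDLS} P. Chru\'sciel, E. Delay, J. Lee and D. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005).
\bibitem[DJ]{DJ} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010).
\bibitem[Gr]{Gr} C. R. Graham, \emph{Volume and area renormalizations for conformally compact Einstein metrics}, Rend. Circ. Mat. Palermo Suppl. 63 (2000).
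\bibitem[GL]{GL} C. R. Graham and J. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).
\bibitem[GK]{GK} K. Grove and H. Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973).
\bibitem[Ko]{Ko} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. 279 (1987).
\bibitem[Kr]{Kr} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).
\bibitem[Le1]{Lee95} J. Lee, \emph{The spectrum of an asymptotically hyperbolic Einstein manifold}, Comm. Anal. Geom. 3 (1995).
\bibitem[Le2]{Lee06} J. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006).
\bibitem[LW]{LW} S. Lee and F. Wang, \emph{Rigidity of Poincar\'e--Einstein manifolds with flat Euclidean conformal infinity}, arXiv:2503.06062.
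\bibitem[LQS]{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem[Lo]{Lo} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.
\bibitem[Ma]{Ma} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).
\bibitem[Mas]{Mas} B. Maskit, \emph{Kleinian Groups}, Springer, 1988.
\bibitem[MWYZ]{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.
\bibitem[Mi]{Mi} J. Milnor, \emph{Groups which act on $S^n$ without fixed points}, Amer. J. Math. 79 (1957).
\bibitem[Na]{Na} H. Nakajima, \emph{Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem}, Adv. Stud. Pure Math. 18-I (1990).
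\bibitem[Q]{Q} J. Qing, \emph{On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. (2003).
\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988).
\end{thebibliography}

\end{document}
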